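# Every Bernstein block is stratified equivalent to a twisted crossed product

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moussaoui proved the Aubert–Baum–Plymen–Solleveld (ABPS) conjecture for split classical groups, as a bijection between a Bernstein component and an extended quotient. We prove the stronger form of the conjecture, an equivalence of algebras, for every Bernstein block of every connected reductive $p$-adic group. For $\mathrm{Sp}_{2n}$ and $\mathrm{SO}_{2n+1}$ we also prove the original conjecture of Aubert, Baum and Plymen, in which the target algebra is commutative.

## 1. Introduction

Let $G$ be a connected reductive group over a non-archimedean local field. Let $\mathfrak s=[M,\sigma]$ be an inertial class with $\sigma$ unitary. Let $T_{\mathfrak s}$ and $W_{\mathfrak s}$ be Bernstein's torus and finite group, and put $k=\mathcal O(T_{\mathfrak s}/W_{\mathfrak s})$.

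We recall the definitions of [BN, ABP, ABPS2]. A $k$-algebra has *finite type* if it is a finitely generated $k$-module. Let $\varphi:E\to B$ be a morphism of such algebras, not necessarily unital.

- $\varphi$ is *spectrum preserving* if, for each primitive ideal $J\subset B$, exactly one primitive ideal of $E$ contains $\varphi^{-1}(J)$, and the resulting map $\operatorname{Prim}B\to\operatorname{Prim}E$ is bijective.
- $\varphi$ is *spectrum preserving with respect to filtrations* if it respects finite filtrations by $k$-ideals and is spectrum preserving on each graded piece.

*Stratified equivalence*, written $\sim$, is generated by these morphisms and by *algebraic variations* of the $k$-structure. The latter are maps $k\to Z(B)[t,t^{-1}]$ all of whose specializations have finite type. The Bernstein ideal $\mathcal H(G)^{\mathfrak s}$ is Morita equivalent to a unital finite type $k$-algebra, and $\sim$ is applied to that algebra. It implies the *geometric equivalence* of [ABP].

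### Previous results

Moussaoui [Mou] constructed a bijection $\operatorname{Irr}(G)^{\mathfrak s}\to\operatorname{Irr}(\mathcal O(T_{\mathfrak s})\rtimes W_{\mathfrak s})$ for split classical groups, compatible with the Langlands correspondence. Solleveld constructed such bijections for affine Hecke algebras [S1] and, with a 2-cocycle, for all $G$ [S2]. He also proved versions in Hochschild homology [S5] and K-theory (see [X1, §4.5]).

These results compare invariants of the two algebras. The equivalence of the algebras themselves was known for:

- $\mathrm{SL}_2$ and $\mathrm{GL}_n$ [ABP];
- inner forms of $\mathrm{GL}_n$ and $\mathrm{SL}_n$ [ABPS1];
- affine Hecke algebras with equal parameters [BN, ABPS2].

The method uses Lusztig's asymptotic algebra. For unequal parameters that algebra depends on his conjectures P1–P15, which are known in special cases such as the quasi-split case and rank two (see [X2, §2.3]). The equivalence for unequal parameters is Conjecture 5.4.1(a) of [S1]. To my knowledge it was open even for general blocks of split classical groups.

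### New results

Let $X_{\rm nr}(M)$ be the torus of unramified characters of $M$. Solleveld [S2, Theorem A] defines an extension $\widetilde W_{\mathfrak s}$ of $W_{\mathfrak s}$ by the finite stabilizer of $\sigma$ in $X_{\rm nr}(M)$. It acts on $X_{\rm nr}(M)$ and carries a 2-cocycle $\natural$.

**Theorem A.** *For every $G$ and every $\mathfrak s$,*
$$\mathcal H(G)^{\mathfrak s}\ \sim\ \mathcal O(X_{\rm nr}(M))\rtimes\mathbb C[\widetilde W_{\mathfrak s},\natural^{-1}].$$
*The induced bijection has the following property. The set $\operatorname{Irr}(G)^{\mathfrak s}$ has a finite partition, with a translated subtorus $Y_d\subset X_{\rm nr}(M)$ and a real cocharacter $\nu_d$ for each part $d$. A representation in part $d$ is sent to a module lying over some $x\in Y_d$. Its cuspidal support is $\sigma\otimes x\exp(\nu_d)$, and it is tempered if and only if $x$ is unitary.*

There is no hypothesis on the characteristic or the residual characteristic.

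**Theorem B.** *Let $\mathcal H(\mathcal R,q)\rtimes\mathbb C[\Gamma_0,\natural]$ be a twisted extended affine Hecke algebra with positive parameters. On each component of type $F_4$, assume that one parameter is $1$ or that $|\log q_{\rm long}/\log q_{\rm short}|\in\{\frac12,1,2,4\}$. Then*
$$\mathcal H(\mathcal R,q)\rtimes\mathbb C[\Gamma_0,\natural]\ \sim\ \mathcal H(\mathcal R,1)\rtimes\mathbb C[\Gamma_0,\natural].$$

**Theorem C.** *If $G$ is a split symplectic or special orthogonal group, then $\mathcal H(G)^{\mathfrak s}\sim\mathcal O(T_{\mathfrak s})\rtimes W_{\mathfrak s}$. If $G=\mathrm{Sp}_{2n}$ or $\mathrm{SO}_{2n+1}$, then moreover*
$$\mathcal H(G)^{\mathfrak s}\sim\mathcal O(T_{\mathfrak s}/\!/W_{\mathfrak s}),\qquad T_{\mathfrak s}/\!/W_{\mathfrak s}=\{(w,t):wt=t\}/W_{\mathfrak s},$$
*and the tempered representations correspond to the points with $t$ unitary. Thus both parts of [ABP, Conjecture 1] hold for these groups.*

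I do not treat the remaining $F_4$ parameters, which do not occur for $p$-adic groups, or the commutative form for $\mathrm{SO}_{2n}$. I make no new claim about $L$-packets.

### Method

We construct maps $H\to B\leftarrow A$, where $H$ is the Hecke algebra and $A$ the crossed product. The algebra $B$ replaces the asymptotic algebra and consists of the invariant endomorphisms of an equivariant vector bundle.

The map $H\to B$ follows Braverman and Kazhdan's idea of gluing standard modules [BK]; see also [BKK]. The main new step is the map $A\to B$. It rests on the fact that intertwining operators are projectively constant on lowest $W$-types (Proposition 3.3). Lowest $W$-types go back to Barbasch and Moy, following Vogan; see [Ciu].

## 2. Hecke orders

Let $X=X_c\exp(\mathfrak a)$ be a complex torus with its polar decomposition, and put $\mathfrak t=\mathfrak a\otimes\mathbb C$. Let $\Gamma$ be a group containing $\mathbb C^\times$ as a central subgroup of finite index. Suppose that $\Gamma/\mathbb C^\times$ acts on $X$ by automorphisms composed with translations by $X_c$. In group algebras, crossed products and representations, we always identify $\mathbb C^\times$ with the scalars. Put
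$$A=\mathcal O(X)\rtimes\Gamma,\qquad k=\mathcal O(X)^\Gamma .$$
Fix an invariant inner product on $\mathfrak a$.

Suppose given a finite $\Gamma$-stable set of *mirrors* $D$, each a translate by $X_c$ of a subtorus of codimension one. Each $D$ carries, $\Gamma$-equivariantly, a number $\kappa_D\in\mathbb R\setminus\{0\}$ and an involution $s_D\in\Gamma$. This involution fixes $D$ pointwise and is a reflection on $\mathfrak a$. The unit conormals of the mirrors form a root system $R$. Fix a positive system $R^+$.

For $x\in X$, the mirrors through $x$ give a root system $R_x$ with parameters $\kappa_\alpha$, and a group $W_x=\langle s_D:x\in D\rangle$. We require that $W_x$ act faithfully on $\mathfrak a$, so that it is a Weyl group. Put
$$\Gamma^x=\{\gamma:\gamma R_x^+\subset R^+\},\qquad \Omega_x=\Gamma_x\cap\Gamma^x .$$
Then $\Gamma=\Gamma^xW_x$ and $\Gamma_x=\Omega_x\ltimes W_x$.

The graded Hecke algebra $\mathbb H_x\subset\mathbb C(\mathfrak t)\rtimes W_x$ is generated by $\mathbb C[\mathfrak t]$ and the elements
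$$N_s=(1+s)\frac{\alpha+\kappa_\alpha}{\alpha}-1\qquad(s=s_\alpha\text{ simple}).$$
These generate a copy $\{N_w\}$ of $W_x$, and $\mathbb H_x=\bigoplus_w N_w\mathbb C[\mathfrak t]$. Put $\widetilde{\mathbb H}_x=\mathbb H_x\rtimes\Omega_x$. The identity $s(\alpha+\kappa_\alpha)=N_s\alpha-\kappa_\alpha$ gives
$$w\prod_{\beta>0,\ w\beta<0}(\beta+\kappa_\beta)=N_w\prod_{\beta>0,\ w\beta<0}\beta+\sum_vN_vp_v,\qquad \deg p_v<\ell(w).\tag{1}$$

For a $\Gamma$-orbit $S\subset X$, let $\mathcal O_S$ be the ring of holomorphic germs at $S$. For $u\in X_c$, let $1_u\in\mathcal O_S$ be the idempotent of $S\cap u\exp\mathfrak a$. Near that set we use the coordinate $\lambda\mapsto u\exp\lambda$.

**Definition.** A *Hecke order* is an algebra $\mathcal O(X)\subset H\subset\mathbb C(X)\rtimes\Gamma$, finite over $k$, such that $H_S=H\otimes_k\mathcal O_S^\Gamma$ satisfies the following for all $S$ and $u$.

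- **(H1)** $\gamma1_u\in H_S$ for $\gamma\in\Gamma^u$.
- **(H2)** $1_uH_S1_u=\widetilde{\mathbb H}_u\,\mathcal O_S1_u$.

It follows that
$$H_S1_u=\bigoplus_{\gamma\in\Gamma^u/\mathbb C^\times}\ \bigoplus_{w\in W_u}\gamma N_w\mathcal O_S1_u.\tag{2}$$
Also, $V\mapsto1_uV$ is an equivalence from finite-dimensional $H$-modules with weights in $\Gamma u\exp\mathfrak a$ to finite-dimensional $\widetilde{\mathbb H}_u$-modules with weights in $\mathfrak a$. We call $V$ *tempered* if the weights of $1_uV$ are nonpositive combinations of simple coroots.

The usual differences of convention are harmless. Writing the fraction in $N_s$ on the left amounts to $(s,\kappa)\mapsto(-s,-\kappa)$. Reversing the tempered cone amounts to $(R^+,\kappa)\mapsto(-R^+,-\kappa)$.

**Example 1.** A twisted extended affine Hecke algebra with positive parameters is a Hecke order, with the Weyl group embedded by Lusztig's normalized intertwiners. Here (H1) and (H2) are Lusztig's reduction theorems [L1, §§8–9], [S1, §2.1]. Mirrors with parameter $0$ are discarded, and their reflections are absorbed into $\Omega_u$.

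**Example 2.** Let $X=X_{\rm nr}(M)$ and $H=\operatorname{End}_G(I_P^G(\sigma\otimes\mathcal O(X)))$. Then $H^{\rm op}$ is Morita equivalent to $\mathcal H(G)^{\mathfrak s}$. Let $\Gamma$ be the central extension of $\widetilde W_{\mathfrak s}$ defined by $\natural$. The mirrors are the components of the zero sets of the rank one Plancherel measures $\mu^\alpha(\sigma\otimes\cdot)$, and $\kappa_D$ records the position of the corresponding poles. We use the following results of [S2].

1. $H\otimes_{\mathcal O(X)}\mathbb C(X)=\mathbb C(X)\rtimes\Gamma$ (Theorem A there).
2. Up to units, $\gamma\in\Gamma$ is a product of rank one operators, one for each positive root $\alpha$ that it makes negative. The factor for $\alpha$ is regular and invertible along $u\exp\mathfrak a$ unless $\alpha\in R_u$ (§§4–6). This gives (H1).
3. The corner at $u$ of the analytic localization of $H$ is the localized algebra $\widetilde{\mathbb H}_u$. The isomorphism is given by $\exp$ on functions and matches the normalized intertwiners (§§6–7). This gives (H2).
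4. For suitable $P$, the resulting equivalences of categories preserve temperedness (Theorem C there).

In item 3 it suffices to match the intertwiners up to holomorphic units. Normalized to be $1$ at $u$, such units form a 1-cocycle. Averaging logarithms shows that it is a coboundary, and conjugation by a unit preserves $H_S$.

Item 3 supplies a lift $s_D$ at each $u\in D\cap X_c$, and we must check that these lifts are consistent. Of the two involutions $\pm s$ over the reflection, it is the one with $(1+s)\alpha^{-1}1_u\in H_{\Gamma u}$. Both cannot have this property, since $\alpha^{-1}1_u\notin H_{\Gamma u}$. The property is open in $u$, and $D\cap X_c$ is connected, so $s_D$ does not depend on $u$. It is equivariant because $\Gamma\subset H_{\Gamma u}$, by (1) and (H1). Thus $H$ is a Hecke order.

Call the parameters *admissible* if on each $F_4$-component of each $R_x$ we have $|\kappa_{\rm long}/\kappa_{\rm short}|\in\{\frac12,1,2,4\}$. Here the pairs $(\alpha,\kappa_\alpha)$ are rescaled so that the roots have their usual lengths. These are the geometric parameters of [S3]. Example 2 is always admissible, by the theorem on $F_4$-components in the introduction of [S4] and Table 1 there.

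**Theorem 2.1.** *Let $H$ be a Hecke order with admissible parameters. There are a unital algebra $B$, two $k$-structures on $B$ joined by finitely many algebraic variations, and homomorphisms*
$$H\longrightarrow B\longleftarrow A$$
*which are spectrum preserving with respect to filtrations, for the first and second structure respectively.*

## 3. Lowest $W$-types

In this section $\mathbb H=\mathbb H_x$, with root system $R=R_x$ and Weyl group $W$. The group $W$ acts on $\mathbb H$-modules through the $N_w$.

For a standard parabolic subsystem $Q$, write $\mathfrak a=\mathfrak a_Q\oplus\mathfrak a^Q$, where $\mathfrak a_Q$ is spanned by the coroots of $Q$. A *datum* is a pair $d=(Q,\delta)$, where $\delta$ is a discrete series module of the graded Hecke algebra of $Q$ on $\mathfrak t_Q$. This means that $\delta$ is irreducible and its weights lie in the open negative cone of $\mathfrak a_Q$. There are finitely many data. Let $\nu_d\in\mathfrak a_Q$ be the antidominant representative of the central character of $\delta$.

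For $\lambda\in\mathfrak t^Q$, let $I(d,\lambda)$ be the module induced from $\delta\otimes\lambda$. Its underlying $W$-module is $\mathbb C[W]\otimes_{W_Q}\delta$. If $wQ^+\subset R^+$ and $wQ$ is standard, transport of structure gives an *associate* datum $wd$. We then have two $W$-maps $I(d,\lambda)\to I(wd,w\lambda)$:
$$r(w,\lambda)(h\otimes v)=hw^{-1}\otimes v,\qquad U(w)(N_g\otimes v)=N_{gw^{-1}}\otimes v .$$
The first is $\mathbb H$-linear and rational in $\lambda$. The second is constant. Both are multiplicative in $w$.

We use the following known facts. For (F1)–(F3) see [DO, §5] and [S1, §3]; they pass to $\mathbb H$ by Lusztig's reduction theorem. For (F4) see [Ev] and [S1, §2.2].

**(F1)** The operator $r(w,\lambda)$ is regular and invertible at $\lambda=0$.

**(F2)** The modules $I(d,0)$ are semisimple. Their summands are exactly the irreducible tempered modules with real weights. The space $\operatorname{Hom}(I(d,0),I(d',0))$ is spanned by the $r(w,0)$ with $wd\cong d'$.

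**(F3)** The stabilizer $W_d$ has a normal subgroup $W_d^0$ which acts faithfully on $\mathfrak a^Q$ as a reflection group. Its reflecting hyperplanes are the polar hyperplanes through $0$ of
$$\lambda\mapsto\prod_{\beta\in R^+\setminus Q}\Big(1+\frac{\kappa_\beta}{\beta(\nu_d+\lambda)}\Big).$$
For $w\in W_d^0$ the operator $r(w,0)$ is scalar. Representatives of $W_d/W_d^0$ give linearly independent operators.

**(F4)** Let $\mu\in\mathfrak a$ be dominant. Let $\tau$ be an irreducible tempered module with real weights for the roots vanishing on $\mu$. The *standard module* induced from $\tau\otimes\mu$ has a unique irreducible quotient. This parametrizes the irreducible modules with real weights. All other composition factors have strictly smaller $|\mu|$.

If $\tau$ comes from $d$, we say that this quotient lies in the *series* of $d$. Series are indexed by association classes of data.

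The modules $I(d,\mu)$ and $I(wd,w\mu)$ have the same character, since characters are polynomial in $\mu$. Their central character has squared norm $|\nu_d|^2+|\mu|^2$. So for every real $\mu$, each composition factor of $I(d,\mu)$ lies either in the series of $d$ or in a series $d'$ with $|\nu_{d'}|>|\nu_d|$.

Below, "tempered" includes having real weights. Solleveld [S3, Theorem 6.2] proves:

**(F5)** For positive admissible parameters, the matrix of restriction from irreducible tempered modules to $W$ is square, and is unitriangular for suitable total orders.

We need the order to respect series.

**Proposition 3.1.** *For admissible parameters, there are a bijection $\pi\mapsto E(\pi)$ from the irreducible tempered modules to $\operatorname{Irr}W$ and an integer-valued function $a$, constant on series, such that*
$$\pi|_W=E(\pi)+\text{a sum of }E(\pi')\text{ with }a(\pi')>a(\pi).$$

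*Proof.* The assertion passes to products. Changing the sign of $\kappa$ on a $W$-orbit of roots only twists all $W$-types by a character. So assume that $R$ is irreducible and $\kappa>0$. If each series contains only one irreducible tempered module, then (F5) suffices.

*Geometric parameters.* Here the irreducible tempered modules $\pi_{e,\psi}$ are indexed by the pairs in a generalized Springer series. Up to a fixed twist, $\pi_{e,\psi}|_W$ is the Springer representation of $(e,\psi)$ plus representations attached to orbits of strictly larger dimension. Parabolic induction of tempered modules preserves the nilpotent element $e$. See [L2, 1.18, 1.21, 1.22], [Ciu], and the proof of [S3, Theorem 6.2].

Take $a$ to be the dimension of the orbit of $e$. This covers the simply laced types and admissible $F_4$. It also covers $B_n=C_n$ when $m=\kappa_{e_i}/\kappa_{e_i-e_j}$ lies in $\frac12\mathbb Z$.

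*Type $B_n$ with $m\notin\frac12\mathbb Z$.* The algebra of type $B_j$ has $p(j)$ discrete series modules, where $p$ is the partition function [OS]. So there are $\sum_jp(n-j)p(j)=|\operatorname{Irr}W|$ series. By (F5), each contains just one irreducible tempered module.

*Type $G_2$.* Let $\alpha$ be the short and $\beta$ the long simple root, and put $b=\kappa_\beta/\kappa_\alpha$. By (F3) the principal series at $0$ is irreducible. Let $I_\alpha$ and $I_\beta$ be induced from the two rank one Steinberg modules. For $\gamma\in\{\alpha,\beta\}$,
$$I_\gamma|_W=\mathrm{sgn}+\varepsilon_\gamma+V+V'.$$
Here $V,V'$ are the two-dimensional representations, and $\varepsilon_\gamma$ is $-1$ on $s_\gamma$ and $1$ on the other simple reflection.

By (F3), $I_\alpha$ is irreducible unless $b=3/2$, and $I_\beta$ is irreducible unless $b=2$. So only these two values remain. Let $\gamma=\alpha$ if $b=3/2$ and $\gamma=\beta$ if $b=2$, and let $\gamma'$ be the other simple root. Frobenius reciprocity splits off a one-dimensional summand $\varepsilon_\gamma$ of $I_\gamma$. Its complement is irreducible, by (F2) and (F3). By (F5) there is exactly one discrete series module $\delta$ besides the Steinberg module.

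To find $\delta$, define $\nu$ by $\alpha(\nu)=-\kappa_\alpha$ and $(3\alpha+2\beta)(\nu)=-\kappa_\beta$. For both values of $b$, the point $\nu$ is regular, and these two orthogonal roots are the only positive roots $\eta$ with $\eta(\nu)=\pm\kappa_\eta$. The classification at regular central character [KR] gives a three-dimensional irreducible module with weights
$$\{w\nu:\ w\alpha>0,\ w(3\alpha+2\beta)>0\}.$$
These lie in the open negative cone, so this module is $\delta$.

The trace of $N_{s_\alpha}$ on $\delta$ is $\sum\kappa_\alpha/\alpha(w\nu)=-1$, because two of the terms cancel. The same holds for $N_{s_\beta}$. The other five tempered modules contain $V$ and $V'$ equally often, so by (F5) $\delta$ does not. After naming $V$ suitably, we get $\delta|_W=\mathrm{sgn}+V$.

In decreasing order of $a$, the series and their types $E(\pi)$ are therefore
$$\mathrm{St}:\mathrm{sgn};\qquad\delta:V;\qquad I_\gamma:\varepsilon_\gamma,V';\qquad I_{\gamma'}:\varepsilon_{\gamma'};\qquad\text{principal series}:\mathrm{triv}.\qquad\square$$

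The bijection $E$ is unique, since a triangular matrix has only one permutation in its support. Write $d\prec d'$ if the two series differ and $I(d,0)$ contains $E(\pi')$ for some $\pi'$ in the series of $d'$. From now on, let $a(d)$ be the length of the longest $\prec$-chain ending at $d$. This choice is invariant under isomorphisms of based root systems with parameters.

The *lowest types* of $d$ are the $E(\pi)$ with $\pi\subset I(d,0)$. Let $I(d)_{\rm low}$ be the sum of their isotypic components in $\mathbb C[W]\otimes_{W_Q}\delta$. Proposition 3.1 gives
$$\operatorname{Hom}_{\mathbb H}(I(d,0),I(d',0))=\operatorname{Hom}_W(I(d)_{\rm low},I(d')_{\rm low}).\tag{3}$$

**Lemma 3.2.** *Let $\mu$ be real. A composition factor of $I(d,\mu)$ contains a lowest type of $d$ if and only if it lies in the series of $d$.*

*Proof.* Use descending induction on $|\nu_d|$. A factor in another series $d'$ has $|\nu_{d'}|>|\nu_d|$, so it contains a lowest type of $d'$. That type occurs in $I(d,0)$, and hence $a(d')>a(d)$. Every $W$-type of the factor occurs in $I(d',0)$, so none is lowest for $d$.

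Now let $L$ lie in the series of $d$. As a $W$-module, its standard module is the restriction of a nonzero summand of $I(d,0)$. It therefore contains a lowest type of $d$. Its other composition factors lie in other series, so this type occurs in $L$. $\square$

Let $Q'\supset Q$ be a standard parabolic subsystem of rank one more, and let $\xi\in\mathfrak a^Q\cap\mathfrak a_{Q'}$ be the $Q'$-dominant unit vector. The *elementary* element $w\in W_{Q'}$ is defined by requiring $wQ^+\subset R^+$ and that $-w\xi$ be $Q'$-dominant. The operator $r(w,\lambda)$ is induced from $Q'$ and depends only on $z=\langle\lambda,\xi\rangle$. Write it as $r(z)$.

**Proposition 3.3.** *There is a rational function $c_w(z)$, regular and nonzero at $0$, such that*
$$r(z)=c_w(z)\,U(w)\quad\text{on }I(d)_{\rm low}.$$
*It depends only on $(Q',d)$, and not on $R$.*

*Proof.* We show that near every $z_0\in\mathbb P^1$, the restriction of $r(z)$ to $I(d)_{\rm low}$ is a scalar function times a regular invertible operator.

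At $z_0=0$ this is (F1). At nonreal $z_0$, the factors $\beta+\kappa_\beta$ in (1), for $w$ and for $w^{-1}$, act invertibly on the inducing module. So $r$ and $r^{-1}$ are regular there. Formula (1) also gives $r(\infty)=U(w)$.

Let $z_0>0$, and let $r_0$ be the leading Laurent coefficient at $z_0$ of the operator for $Q'$. It is a nonzero homomorphism out of a standard module. By (F4), the composition factors of its kernel lie in series $d'$ with $|\nu_{d'}|>|\nu_d|$. This remains true after induction to $\mathbb H$. By Lemma 3.2, the induced kernel contains no lowest type of $d$. So the leading coefficient of $r$ is injective, hence bijective, on lowest parts.

For $z_0<0$, apply the same argument to $r^{-1}$, which is an elementary operator with positive parameter.

Thus $r|_{I(d)_{\rm low}}$ defines a morphism from $\mathbb P^1$ to a projective linear group. That group is affine, so the morphism is constant. This gives $c_w$, with $c_w(\infty)=1$.

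The order of $c_w$ is that of $r$ at each $z_0>0$, minus that of $r^{-1}$ at each $z_0<0$, and zero elsewhere. These orders do not change under induction, so $c_w$ depends only on $(Q',d)$. $\square$

## 4. Two actions on one family

We return to a Hecke order $H$ with admissible parameters. A *flat* $Y$ is a connected component of an intersection of mirrors; $X$ itself is included. Let $R_Y$, $W_Y$ and $\Gamma^Y$ be the objects attached to a generic point of $Y$. Write $\mathfrak a=\mathfrak a_Y\oplus\mathfrak a^Y$, with $\mathfrak a^Y$ tangent to $Y$. The flats through $x$ correspond to the parabolic subsystems of $R_x$.

A *datum* is now a pair $d=(Y,\delta)$, where $\delta$ is a discrete series module of the graded Hecke algebra $\mathbb H_Y$ of $R_Y$ on $\mathfrak t_Y$, taken up to isomorphism. Put $\mathcal Y=\bigsqcup_dY$. We always write a point of $\mathcal Y$ as
$$y=(d,x),\qquad x=u\exp\mu\in Y,\qquad u\in X_c,\quad\mu\in\mathfrak a^Y .$$
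The group $\Gamma$ acts on $\mathcal Y$. On the component of $d$, elements of $\Gamma^Y$ act by transport of structure and $W_Y$ acts trivially. Put
$$V_d=\mathbb C[\Gamma]\otimes_{W_Y}\delta=\bigoplus_{g\in\Gamma^Y/\mathbb C^\times}g\otimes\delta,\qquad\mathcal V_d=V_d\otimes\mathbb C(Y).$$

For $\gamma\in\Gamma^Y$, define $U(\gamma):\mathcal V_d\to\mathcal V_{\gamma d}$ by
$$g\otimes v\otimes f\ \mapsto\ g\gamma^{-1}\otimes v\otimes\gamma(f).$$
This uses an identification of $\gamma\delta$ with its chosen model, so it is defined up to a constant. The multiples of the $U(\gamma)$ with $\gamma d=d$ form a group $\mathcal G_d$, which is finite modulo scalars. Let $\mathcal G_y$ be the stabilizer of $y$ in it.

**The action of $A$.** The algebra $A$ acts $\mathcal O(Y)$-linearly on $V_d\otimes\mathcal O(Y)$. The group $\Gamma$ acts by left multiplication, and $f\in\mathcal O(X)$ acts on $g\otimes\delta$ by the function $x\mapsto f(gx)$. This action commutes with the $U(\gamma)$.

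**The action of $H$.** Expand functions on $X$ along $(x,\eta)\mapsto x\exp\eta$, with $x\in Y$ and $\eta\in\mathfrak t_Y$. The completion
$$\widehat{\mathbb H}_Y=\bigoplus_{w\in W_Y}N_w\prod_{\eta_0\in W_Y\nu_d}\mathbb C(Y)[[\eta-\eta_0]]$$
acts on $\delta\otimes\mathbb C(Y)$. Its ring of fractions contains $\mathbb C(X)\rtimes W_Y$. For $h\in H$ and $g\in\Gamma^Y$, write
$$hg=\sum_{g'\in\Gamma^Y/\mathbb C^\times}g'h_{g',g},\qquad h_{g',g}\in\mathbb C(X)\rtimes W_Y .$$

We claim that $h_{g',g}\in\widehat{\mathbb H}_Y$. Write $h_{g',g}=\sum N_wf_w$ with fractions $f_w$. Choose $u\in Y\cap X_c$ with $R_u=R_Y$. By (H1) and (2), the $f_w$ are holomorphic at the points $u\exp\eta_0$. So they are power series over the field $K$ of meromorphic germs on $Y$ at $u$. The extension $\mathbb C(Y)[[\eta-\eta_0]]\subset K[[\eta-\eta_0]]$ is faithfully flat, and the claim follows.

Hence
$$h(g\otimes v)=\sum_{g'}g'\otimes h_{g',g}v\tag{4}$$
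defines a $\mathbb C(Y)$-linear action of $H$ on $\mathcal V_d$. It commutes with the $U(\gamma)$, because left and right multiplications commute. An element $f\in k$ acts by the function $x\mapsto f(x\exp\nu_d)$.

## 5. A vector bundle for $H$

Put $L_d=H\cdot(1\otimes\delta\otimes\mathcal O(Y))$. This is a finitely generated $\mathcal O(Y)$-submodule of $\mathcal V_d$. Let $L_y$ be its analytic stalk at $y$, a module over the ring $\mathcal O_y$ of holomorphic germs on $Y$.

Call $y$ *dominant* if $R_Y$ is standard in $R_u$ and $\mu$ is $R_u$-dominant. Then $R_Y\subset R_x\subset R_u$ is a chain of standard parabolic subsystems. Write $I_x$ and $I_u$ for the modules of §3 over $\mathbb H_x$ and $\mathbb H_u$. A tilde denotes further induction to $\widetilde{\mathbb H}_x$ or $\widetilde{\mathbb H}_u$. The operators $r$ extend to these modules by the same formula, and $r(\omega,\lambda)=U(\omega)$ for $\omega\in\Omega_x$.

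**Lemma 5.1.** *Let $y$ be dominant. Then, as a family over the germ of $\mathfrak t^Y$ at $\lambda=\mu$,*
$$L_y=\bigoplus_{g\in\Gamma^u/\mathbb C^\times}g\,I_u(d,\lambda).$$
*If $\gamma\in\Gamma^Y$ and $\gamma y$ is also dominant, then $U(\gamma)L_y=L_{\gamma y}$.*

*Proof.* Let $S=\Gamma x\exp\nu_d$. Formula (4) extends to $H_S$. On $1\otimes\delta\otimes\mathcal O_y$, the idempotent $1_u$ acts as the identity, and the parabolic subalgebra of $\mathbb H_u$ for $R_Y$ acts by $\delta\otimes\lambda$. By (2), the displayed sum maps onto $L_y$.

By (1), after extending scalars to meromorphic germs, the image contains $gw\otimes\delta$ for all $g\in\Gamma^u$ and $w\in W_u\cap\Gamma^Y$. So the image has rank $\dim V_d$. The source is free of that rank, and the map is therefore an isomorphism.

Write $\gamma=gw$ with $g\in\Gamma^u$ and $w\in W_u$. Then $wy$ is dominant, so $w\mu=\mu$ and $w\in W_x$. On each summand, $U(w)$ is $r(w,\lambda)$, since both are $\mathbb H_u$-linear and send $1\otimes v$ to $w^{-1}\otimes v$. This operator is induced from the operator of $\mathbb H_x$ at $\lambda-\mu$. It is regular and invertible by (F1).

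Finally, $U(g)L_{wy}=L_{\gamma y}$ follows from (H1), applied to $g$ and $g^{-1}$. $\square$

The *types* of a representation of $\mathcal G_y$ are the irreducible representations occurring in it. We write $\Lambda(y)$ for the fibre of a bundle $\Lambda$ at $y$.

**Proposition 5.2.** *There are $H$-stable locally free lattices $\Lambda^H_d\subset\mathcal V_d$, permuted by the $U(\gamma)$, with the following properties at each dominant $y$.*

1. *We have $1_u\Lambda^H(y)=\widetilde I_u(d,\mu)$.*
2. *As a $\mathcal G_y$-module, $\Lambda^H(y)$ is a multiple of $\widetilde I_x(d,0)$, on which $U(\gamma)$ acts by $r(\gamma,0)$.*
3. *The kernel $\mathcal N_y$ of this action acts faithfully on $\mathfrak a^Y$ as a reflection group. The types of $\Lambda^H(y)$ are exactly the irreducible representations of $\mathcal G_y$ that are trivial on $\mathcal N_y$.*

*Proof.* Let $C$ run over the chambers cut out in $\mathfrak a^Y$ by the roots of $R$ not vanishing on $\mathfrak a^Y$. Choose $\gamma_C\in\Gamma^Y$ carrying $C$ into the closed dominant chamber. The sets $Y_C=(Y\cap X_c)\exp\overline C$ form a finite closed cover of $Y$ in the classical topology. The element $\gamma_C$ makes every point of $Y_C$ dominant. In particular, every orbit in $\mathcal Y$ contains a dominant point.

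Put $L^C=U(\gamma_C)^{-1}L_{\gamma_Cd}$. By Lemma 5.1, $L^C$ is free at each point of $Y_C$, and $L^C$ and $L^{C'}$ have the same stalks on $Y_C\cap Y_{C'}$. By faithful flatness, this also holds for algebraic stalks.

Let $Z\subset Y$ be an irreducible hypersurface. If $Z$ meets $Y_C\cap Y_{C'}$, then $L^C$ and $L^{C'}$ agree at the generic point of $Z$. Since $Z$ is connected, all $L^C$ with $Z\cap Y_C\neq\emptyset$ have the same localization $\Lambda_Z$ there.

Put $\Lambda^H_d=\bigcap_Z\Lambda_Z$. For almost all $Z$, every $L^C$ has localization $\Lambda_Z$. So $\Lambda_d^H$ is a reflexive lattice with localizations $\Lambda_Z$. At a point of $Y_C$ it agrees with the free module $L^C$ in codimension one, and hence equals it. So it is locally free and $H$-stable, and it is equivariant by Lemma 5.1.

Items 1 and 2 follow from Lemma 5.1 and induction in stages. Here $\Omega_x\subset\Omega_u$, because $\mu$ is dominant.

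For item 3, operators $r(\omega w,0)$ with different $\omega\in\Omega_x/\mathbb C^\times$ send $1\otimes I_x(d,0)$ into different summands. Together with (F3), this shows that $\mathcal N_y\cong W_d^0$ and that the twisted group algebra of $\mathcal G_y/\mathcal N_y$ acts faithfully. $\square$

## 6. A vector bundle for $A$

The fibres of $V_d\otimes\mathcal O(Y)$ do not in general have the same types as those of $\Lambda^H$. We correct this in two steps.

**Twisting by a divisor.** A *wall* of $Y$ is a flat $F\subset Y$ of codimension one. Choose a side of $F$, that is, a unit vector $\xi\in\mathfrak a^Y\cap\mathfrak a_F$. Let $w_\pm\in W_F\cap\Gamma^Y$ make $\pm\xi$ dominant for $R_F$. Then $w=w_-w_+^{-1}$ is elementary for the datum $w_+d$. Put
$$t(d,F,\xi)=c_w(0)\in\mathbb C^\times .$$
This constant is $\Gamma$-invariant, and changing the side inverts it. Let $\Delta_d\subset Y$ be the union of the walls with $t=-1$. Let $L'_d\subset V_d\otimes\mathcal O(Y)$ consist of the sections vanishing on $\Delta_d$. These bundles are $A$-stable and equivariant.

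The $x$-weight space of $\mathcal O(X)$ in $L'(y)$ is $\mathbb C[\Gamma_x]\otimes_{W_Y}\delta$, tensored with a line. For dominant $y$, we identify it with $\widetilde I_x(d,0)$ as a $\Gamma_x$-module. Let $\widetilde I_x(d)_{\rm low}$ be the subspace induced from $I_x(d)_{\rm low}$. It is the sum of the isotypic components of those $W_x$-types $E(\pi)$ with $a(\pi)=a(d)$. All other $W_x$-types that occur have larger $a$.

**Lemma 6.1.** *Let $y$ be dominant and let $U(\gamma)\in\mathcal G_y$. On $\widetilde I_x(d)_{\rm low}\subset L'(y)$, this element acts as $r(\gamma,0)$.*

*Proof.* Write $\gamma=\omega w$ with $\omega\in\Omega_x$ and $w\in W_x$. The walls through $x$ cut $\mathfrak a^Y$ into chambers. Let $C$ be the dominant one. Choose a minimal gallery $C=C_0,\dots,C_n=\gamma^{-1}C$, crossing walls $F_1,\dots,F_n$. Let $t_i$ be the constant of $F_i$ on the side of $C$.

Let $v_i\in W_x\cap\Gamma^Y$ make $C_i$ dominant. Then $v_0=1$ and $v_n=w$. Each $v_iv_{i-1}^{-1}$ is elementary, and is obtained by transport of structure from the element defining $t_i$. By Proposition 3.3,
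$$r(\gamma,0)=t_1\cdots t_n\,U(\gamma)\quad\text{on }\widetilde I_x(d)_{\rm low}\subset V_d .$$

For any $t$, the number of walls through $x$ with constant $t$ on the side of $C$ equals the corresponding number for $\gamma^{-1}C$. Hence $t$ and $t^{-1}$ occur equally often among the $t_i$. So $t_1\cdots t_n=(-1)^j$, where $j$ is the number of $F_i$ contained in $\Delta_d$.

In exponential coordinates at $x$, a local equation of $\Delta_d$ is the product of the unit linear forms defining its walls through $x$. The element $\gamma$ multiplies this product by $(-1)^j$, which proves the lemma. $\square$

**Removing unwanted types.** Let $\Lambda^A_d\subset L'_d$ be the sum of the images of all $\mathcal G_d$-equivariant $\mathcal O(Y)$-linear maps $\Lambda^H_d\to L'_d$. It is equivariant. It is also $A$-stable, because $A$ commutes with $\mathcal G_d$ and $\mathcal O(Y)$.

**Proposition 6.2.** *The module $\Lambda^A_d$ is locally free, and $\Lambda^A(y)$ has the same types as $\Lambda^H(y)$. For dominant $y$, its generalized $x$-weight space is, as a $\Gamma_x\times\mathcal G_y$-module,*
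$$\widetilde I_x(d)_{\rm low}\oplus V'.$$
*Here $U(\gamma)$ acts on the first summand by $r(\gamma,0)$, and all $W_x$-types of $V'$ have $a>a(d)$.*

*Proof.* We may assume that $y$ is dominant. Put $\mathcal N=\mathcal N_y$, and let $\widehat{\mathcal O}$ be the completed local ring at $y$. By complete reducibility, each completed bundle is equivariantly isomorphic to $\widehat{\mathcal O}$ tensored with its fibre. For $L'$, use the constant frame times the local equation above. This trivialization respects the action of $\Gamma_x$ and the decomposition according to weights.

Taking invariants commutes with completion. So Proposition 5.2(3) gives
$$\widehat\Lambda^A_y=\widehat{\mathcal O}\cdot\big(\widehat{\mathcal O}\otimes L'(y)\big)^{\mathcal N}.$$
By Chevalley's theorem, $\widehat{\mathcal O}=\widehat{\mathcal O}^{\mathcal N}\otimes\mathcal P$. Here the space $\mathcal P$ of harmonic polynomials is $\mathcal G_y$-stable and is the regular representation of $\mathcal N$. The multiplication map
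$$\widehat{\mathcal O}\otimes_{\widehat{\mathcal O}^{\mathcal N}}\big(\widehat{\mathcal O}\otimes L'(y)\big)^{\mathcal N}\longrightarrow\widehat{\mathcal O}\otimes L'(y)$$
has a free source, and is generically bijective by Galois descent. It is therefore injective. Thus $\widehat\Lambda_y^A$ is free, with fibre
$$\Lambda^A(y)=(\mathcal P\otimes L'(y))^{\mathcal N}.$$

By Lemma 6.1, $\mathcal N$ acts trivially on $\widetilde I_x(d)_{\rm low}$. Since $\mathcal P^{\mathcal N}=\mathbb C$, this subspace contributes exactly itself. The other $W_x$-types give $V'$.

All types of $\Lambda^A(y)$ are trivial on $\mathcal N$. Conversely, each such type occurs in $\widetilde I_x(d,0)$. Its isotypic component is a nonzero $\mathbb H_x$-summand, and so meets $\widetilde I_x(d)_{\rm low}$. $\square$

## 7. Proof of Theorem 2.1

Put $\Lambda=\Lambda^H\oplus\Lambda^A$ and
$$B=\bigoplus_{d\bmod\Gamma}\operatorname{End}_{\mathcal O(Y)}(\Lambda_d)^{\mathcal G_d}.$$
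The actions on the two summands give homomorphisms $H\to B\leftarrow A$.

### The $k$-structures

Choose vectors $\eta_d\in\mathfrak a$ fixed by $\{\gamma\in\Gamma^Y:\gamma d=d\}$. Let $f\in k$ act on the summand $d$ by $x\mapsto f(x\exp\eta_d)$. This structure has finite type, because every translate of $Y$ is finite over $X/\Gamma$. The map from $H$ is $k$-linear for $\eta_d=\nu_d$, and the map from $A$ is $k$-linear for $\eta_d=0$.

The permitted families $(\eta_d)$ form a real vector space defined over $\mathbb Q$. So $(\nu_d)=\sum_ib_i(h_d^i)$, with $b_i\in\mathbb R$ and permitted families of cocharacters $h^i_d$. For each $i$, the formula
$$f\longmapsto\Big(x\mapsto f\big(x\,h_d^i(t)\textstyle\prod_{j<i}h^j_d(e^{b_j})\big)\Big),\qquad t\in\mathbb C^\times,$$
is an algebraic variation. Together these variations join the two structures.

### A criterion

We first note a general fact. If $E\subset E'$ are finite type $k$-algebras, each with a unit, then every simple $E$-module is a composition factor of a simple $E'$-module. Indeed, it is killed by a maximal ideal $\mathfrak m$ of $k$. By Artin–Rees, $E\cap\mathfrak m^nE'\subset\mathfrak mE$ for large $n$. So the module is a subquotient of the finite-dimensional module $E'/\mathfrak m^nE'$.

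Averaging shows that $B\to\operatorname{End}(\Lambda(y))^{\mathcal G_y}$ is onto. By the fact just noted, the simple $B$-modules are
$$B(y,\rho)=\operatorname{Hom}_{\mathcal G_y}(\rho,\Lambda(y)),$$
where $\rho$ is a type of $\Lambda(y)$ and pairs $(y,\rho)$ are taken modulo $\Gamma$.

**Lemma 7.1.** *Let $\varphi:E\to B$ be a morphism of finite type $k$-algebras, where $E$ has a unit. Let $\ell:\mathcal Y\to\{1,\dots,n\}$ be $\Gamma$-invariant, with each set $\{\ell>j\}$ Zariski closed. Suppose there is a bijection $B(y,\rho)\mapsto E(y,\rho)$ onto $\operatorname{Irr}E$ with the following property: the composition factors of $\varphi(1)B(y,\rho)$ are $E(y,\rho)$ and modules $E(y',\rho')$ with $\ell(y')>\ell(y)$. Then $\varphi$ is spectrum preserving with respect to filtrations.*

*Proof.* Let $J_j\subset B$ be the ideal of sections vanishing on $\{\ell>j\}$. Put $I_0=0$ and $I_j=\varphi^{-1}(J_j)$ for $j>0$. Since $\{\ell>j\}$ is closed, the simple modules of $B/J_j$ are the $B(y,\rho)$ with $\ell(y)>j$.

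For $j>0$, the algebra $E/I_j$ embeds in $B/J_j$. By the fact above, its simple modules are exactly the $E(y,\rho)$ with $\ell(y)>j$. Thus the simple modules of $I_j/I_{j-1}$ and of $J_j/J_{j-1}$ are both indexed by the pairs with $\ell(y)=j$.

For such a pair, $E(y,\rho)$ is the only composition factor of $B(y,\rho)$ on which $I_j$ acts nontrivially. This says that $I_j/I_{j-1}\to J_j/J_{j-1}$ is spectrum preserving. $\square$

### Clifford theory

Call a family of semisimple modules $P_y$, equipped with operators $U(\gamma)$, *complete* for a class of simple modules if:

- its summands make up exactly that class;
- each $\operatorname{Hom}(P_y,P_{y'})$ is spanned by the $U(\gamma)$ with $\gamma y=y'$.

By the double commutant theorem, the nonzero multiplicity spaces $\operatorname{Hom}_{\mathcal G_y}(\rho,P_y)$ are then simple. They parametrize the class by conjugacy classes of pairs $(y,\rho)$.

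Completeness passes from an algebra $\mathbb A$ and a group $W$ to $\mathbb A\rtimes\Omega$ and $W\rtimes\Omega$, when $\Omega$ permutes the family. Indeed, the induced modules $\widetilde P_y$ are semisimple. By Frobenius reciprocity they contain every simple module lying over the given class, and
$$\operatorname{Hom}(\widetilde P_y,\widetilde P_{y'})=\bigoplus_{\omega\in\Omega/\mathbb C^\times}\operatorname{Hom}(P_{\omega y},P_{y'})\circ U(\omega).$$

### The map $H\to B$

Fix $u$, and let $y$ run over the dominant points with unitary part $u$. The module $I_u(d,\mu)$ is induced from $I_x(d,0)\otimes\mu$, so it is a sum of standard modules. Let $P_y$ be its maximal semisimple quotient. By (F2) and (F4), the $P_y$ are complete for the simple $\mathbb H_u$-modules with real weights. Hence the $\widetilde P_y$ are complete for those of $\widetilde{\mathbb H}_u$.

Every nonzero summand of $\widetilde I_u(d,\mu)$ has nonzero image in $\widetilde P_y$. So $\widetilde P_y$ has the same types as $\Lambda^H(y)$. By Proposition 6.2, these are the types of $\Lambda(y)$. We obtain a bijection $B(y,\rho)\mapsto H(y,\rho)$ onto $\operatorname{Irr}H$, defined by
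$$1_uH(y,\rho)=\operatorname{Hom}_{\mathcal G_y}(\rho,\widetilde P_y).$$

By (F4), the other composition factors of $\operatorname{Hom}_{\mathcal G_y}(\rho,\Lambda^H(y))$ come from data $d'$ with $|\nu_{d'}|>|\nu_d|$. The function $|\nu_d|$ is constant on the components of $\mathcal Y$. Lemma 7.1 applies, with $\ell$ enumerating its values in increasing order.

### The map $A\to B$

The simple $A$-modules over $\Gamma x$ correspond to the irreducible representations of $\Gamma_x$. Composition factors are detected by the action of $\Gamma_x$ on the generalized $x$-weight space.

Choose $x=u\exp\mu$ in its orbit with $\mu$ dominant, and let $y$ run over the dominant points above $x$. By (F2), (3) and Proposition 3.1, the modules $I_x(d)_{\rm low}$, with the operators $r(w,0)$, are complete for $\operatorname{Irr}W_x$. Hence the spaces
$$\operatorname{Hom}_{\mathcal G_y}\big(\rho,\widetilde I_x(d)_{\rm low}\big)$$
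parametrize $\operatorname{Irr}\Gamma_x$. This gives a bijection $B(y,\rho)\mapsto A(y,\rho)$ onto $\operatorname{Irr}A$.

Let $a(y)$ be the value of $a$ on the series of $d$ in $\mathbb H_x$. This extends to a $\Gamma$-invariant function on $\mathcal Y$. By Proposition 6.2, the other composition factors of $\operatorname{Hom}_{\mathcal G_y}(\rho,\Lambda^A(y))$ are modules $A(y',\rho')$ with $y'$ above $x$ and $a(y')>a(y)$.

Let $\ell$ enumerate the pairs $(\operatorname{rank}R_x,a(y))$ in lexicographic order. On the component of $d$, the value $a(y)$ depends only on the smallest flat containing $x$. Passing to a smaller flat increases the rank. So each set $\{\ell>j\}$ is a union of flats, and is closed. Lemma 7.1 applies. This proves Theorem 2.1. $\square$

## 8. Proofs of Theorems A, B and C

**Theorems A and B.** Apply Theorem 2.1 to Examples 2 and 1 respectively. In Example 2, passing to opposite algebras replaces $\natural$ by $\natural^{-1}$. A simple module and its dual have the same annihilator and the same weights.

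The induced bijection is $H(y,\rho)\mapsto A(y,\rho)$. The second module lies over $\Gamma x$. The first has central character $\Gamma x\exp\nu_d$, which is the cuspidal support of the corresponding representation of $G$. By (F4) it is tempered exactly when $\mu=0$. The partition is by the $\Gamma$-orbit of $d$. $\square$

**Theorem C.** For symplectic and special orthogonal groups, $\natural$ is trivial ([Hei]; see the introduction of [S2]). The stabilizer of $\sigma$ acts freely on $X_{\rm nr}(M)$. So the algebra in Theorem A is Morita equivalent to $\mathcal O(T_{\mathfrak s})\rtimes W_{\mathfrak s}$. This proves the first assertion.

Now let $G=\mathrm{Sp}_{2n}$ or $\mathrm{SO}_{2n+1}$. Group the general linear factors of $\sigma$ by inertial class up to duality, choosing self-dual representatives when possible. Then $(T,W)=(T_{\mathfrak s},W_{\mathfrak s})$ is a product of pairs of the following kinds, with the standard actions:
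$$\big((\mathbb C^\times)^e,\ S_e\big),\qquad\big((\mathbb C^\times)^e,\ \{\pm1\}^e\rtimes S_e\big).$$

We apply the construction a second time, to an auxiliary Hecke order for $(T,W)$. On factors of the first kind, take the affine Hecke algebra of $\mathrm{GL}_e$ with parameter greater than $1$. On factors of the second kind, take the three-parameter affine Hecke algebra of the root datum $(\mathbb Z^e,B_e)$. Its mirrors are $t_i=t_j^{\pm1}$, $t_i=1$ and $t_i=-1$. Choose its parameters so that the ratios $m$ at $t_i=1$ and at $t_i=-1$ are both irrational.

Every stabilizer in $W$ is generated by the reflections in these mirrors. Every $R_x$ is a product of systems of type $A$ and systems of type $B$ with irrational $m$. By the count in Proposition 3.1, and the same count in type $A$, each series contains one irreducible tempered module. So there is exactly one type at each $y\in\mathcal Y$, and the inclusion $\mathcal O(\mathcal Y/W)\to B$ is spectrum preserving. With the $k$-structure $\eta_d=0$, we obtain
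$$\mathcal O(T)\rtimes W\ \longrightarrow\ B\ \longleftarrow\ \mathcal O(\mathcal Y/W).$$

It remains to identify $\mathcal Y/W$. Each component of a fixed set $T^w$ is a flat $Y$, and $w$ is elliptic in $W_Y$. Therefore
$$T/\!/W=\Big(\bigsqcup_{(Y,c)}Y\Big)\Big/W,$$
where $c$ runs over the elliptic conjugacy classes of $W_Y$.

A factor of type $A$ has one elliptic class and one discrete series module. A factor of type $B_j$ has $p(j)$ of each. The stabilizer of $Y$ permutes the type $A$ factors and acts on each type $B$ factor by inner automorphisms. So it acts trivially both on the elliptic classes and on the discrete series.

Choosing a bijection between these two sets for each orbit of flats gives $\mathcal Y/W\cong T/\!/W$ over $T/W$. This last equivalence preserves the projection to $T/W$, so the assertion on tempered representations follows from Theorem A. $\square$
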